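\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\eqd}{\overset{d}{=}}

\title{Limit Laws for the Secular Coefficients\\ at Every Degree and Every Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

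\begin{abstract}
We find the limiting distribution of the $n$-th coefficient of the characteristic polynomial of the Circular $\beta$-Ensemble of size $N$, for every $\beta>0$ and in every regime in which $n$ and $N-n$ tend to infinity. Earlier limit theorems required both $\beta\ge2$ and $n=o(N)$. Given a Gaussian multiplicative chaos, the limit is Gaussian when $\beta\geq2$ and stable of index $\sqrt{2\beta}$ when $\beta<2$. Its form changes when $n$ stays within a bounded distance of $N/2$. In particular we obtain the law of the middle coefficient for Haar unitary matrices, a problem that goes back to Diaconis and Gamburd. The answer depends on the parity of $N$, and for even $N$ it is a randomly rotated Student variable with two degrees of freedom. The result also covers the Fourier coefficients of the supercritical holomorphic multiplicative chaos.
\end{abstract}

\section{Introduction}

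Fix $\beta>0$. The \emph{Circular $\beta$-Ensemble} is the law of $N$ angles in $[0,2\pi)$ with density proportional to $\prod_{j<k}|e^{\ii\vartheta_j}-e^{\ii\vartheta_k}|^\beta$. For $\beta=2$ it describes the spectrum of a Haar unitary matrix. Its \emph{secular coefficients} $c_n^{(N)}$ are defined by
\[
 \chi_N(z)=\prod_{j=1}^N(1-ze^{-\ii\vartheta_j})=\sum_{n=0}^Nc_n^{(N)}z^n .
\]
For $0<n<N$ the variables $c_n^{(N)}$ and $c_{N-n}^{(N)}$ have equal moduli and rotation invariant laws, so we always take $2n\le N$.

Diaconis and Gamburd \cite{DG} asked how $c_n^{(N)}$ is distributed when $n$ grows with $N$, with the middle coefficient at $\beta=2$ as the main example. Najnudel, Paquette and Simm \cite{NPS} showed that this coefficient tends to zero, and they obtained a limit law for $\beta>4$ and $n=o(N)$. Najnudel, Paquette, Simm and Vu \cite{NPSV} extended that law to $\beta>2$, still for $n=o(N)$. Atherfold and Najnudel \cite{AN} reached $\beta=2$, under the condition $N/(n\sqrt{\log n}\log\log n)\to\infty$. We know of no limit theorem with $n$ proportional to $N$, nor of any with $\beta<2$. Both problems are raised in \cite[Section 1.6]{NPS}.

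In this paper we remove all restrictions on $\beta$ and on $n/N$. Here is the simplest new case.

\begin{theorem}[The middle coefficient]\label{th:middle}
Let $\beta=2$. As $N\to\infty$ through even integers,
\[
 (\pi\log N)^{1/4}\,c^{(N)}_{N/2}\ \overset{d}{\longrightarrow}\ e^{\ii\phi}\,\mathcal X/\sqrt{\mathcal E},
\]
where $\phi$ is a uniform angle, $\mathcal X$ is a standard real normal variable, $\mathcal E$ is a standard exponential variable, and the three are independent. The modulus of the limit has distribution function $x/\sqrt{2+x^2}$. Through odd integers, $(\pi\log N)^{1/4}c^{(N)}_{\lfloor N/2\rfloor}$ converges to a different law.
\end{theorem}

\subsection{Multiplicative chaos}

Put $\theta=2/\beta$ and $G(z)=\sum_{k\ge1}\mathcal N_kz^k/\sqrt k$, with independent standard complex normal $\mathcal N_k$. Inside the unit disc $\D$, the polynomial $\chi_N$ converges in law to $e^{\sqrt\theta G}$. The boundary value of this function is the \emph{holomorphic multiplicative chaos} of \cite{NPS}. We include it as the case $N=\infty$ by setting $c_n^{(\infty)}=[z^n]e^{\sqrt\theta G(z)}$.

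For $\theta\le1$, the Gaussian multiplicative chaos on the unit circle $\T$ is the weak limit in probability
\begin{equation}\label{eq:gmc}
 \mathrm{GMC}_\theta=\lim_{r\uparrow1}\Bigl(\log\frac1{1-r^2}\Bigr)^{\frac12\mathbf 1_{\theta=1}}(1-r^2)^\theta\,\bigl|e^{\sqrt\theta G(re^{\ii\vartheta})}\bigr|^2\,\frac{d\vartheta}{2\pi}.
\end{equation}
It is finite, nonzero and has no atoms. Its total mass has the law of $\mathcal E^{-\theta}/\Gamma(1-\theta)$ for $\theta<1$, and of $1/(\sqrt\pi\,\mathcal E)$ for $\theta=1$; see \cite{JS,Remy,CN,AN}. Throughout we write
\[
 \mu=\mathrm{GMC}_{\min(\theta,1)},\qquad \M=\mu(\T),\qquad \alpha=\min(2,\sqrt{2\beta}),
\]
and
\[
 w_n=\begin{cases}n^{(\theta-1)/2},&\theta<1,\\ (\log n)^{-1/4},&\theta=1,\\ n^{\sqrt\theta-1}(\log n)^{-\frac34\sqrt\theta},&\theta>1.\end{cases}
\]

\subsection{The limit laws}

\begin{theorem}[All phases and all degrees]\label{th:main}
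Let $\beta>0$. Let $n\to\infty$, and let $N=N_n\in[2n,\infty]$ satisfy
\[
 n/N\to\kappa\in[0,\tfrac12],\qquad N-2n\to d\in\{0,1,2,\dots,\infty\}.
\]
Then $c_n^{(N)}/w_n$ converges in distribution to a variable $\mathsf c$ with
\begin{equation}\label{eq:main}
 \E\, e^{\ii\Re(\bar\xi\,\mathsf c)}=\E\exp\Bigl(-C(\theta,\kappa)\,|\xi|^\alpha\int_0^{2\pi}\bigl|\cos\bigl(\phi+\tfrac d2\vartheta\bigr)\bigr|^\alpha\,\mu(d\vartheta)\Bigr),\qquad\xi\in\C .
\end{equation}
Here $\phi$ is a uniform angle independent of $\mu$, and for $d=\infty$ the function $|\cos|^\alpha$ is replaced by its mean value. The constant $C(\theta,\kappa)$ lies in $(0,\infty)$. For $\theta\le1$ it equals $(1-\kappa)^{\theta-1}/(2\Gamma(\theta))$.
\end{theorem}
\begin{proof} See Section \ref{sec:gauss} for $\theta\le1$ and Section \ref{sec:stable} for $\theta>1$.\end{proof}

Every sequence with $n\to\infty$ has a subsequence satisfying the two hypotheses, so the theorem lists all possible limits. For $\theta\le1$, formula \eqref{eq:main} says that
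\begin{equation}\label{eq:explicit}
 \mathsf c\eqd\sqrt{\frac{(1-\kappa)^{\theta-1}\M}{\Gamma(\theta)}}\;e^{\ii\phi}\Bigl(\sqrt{\tfrac{1+\varrho}2}\,\mathcal X+\ii\sqrt{\tfrac{1-\varrho}2}\,\mathcal X'\Bigr),
 \qquad \varrho=\frac1\M\Bigl|\int_\T z^{d}\,\mu(dz)\Bigr|,
\end{equation}
where $\mathcal X,\mathcal X'$ are further independent real normal variables and $\varrho=0$ if $d=\infty$. The case $\kappa=0$ contains the limit laws for a single coefficient found in \cite{NPS,NPSV,AN}. For $\theta>1$ and $d=\infty$, the limit is $\mathcal E^{-1/\alpha}$ times an independent isotropic $\alpha$-stable variable.

\begin{proof}[Proof of Theorem \ref{th:middle}]
For even $N$ we have $d=0$ and $\varrho=1$ in \eqref{eq:explicit}, and $\P(\mathcal X^2\le x^2\mathcal E)=\E e^{-\mathcal X^2/x^2}=x/\sqrt{2+x^2}$. For odd $N$ we have $d=1$, and $\varrho<1$ because $\mu$ has no atoms. The function $\varrho\mapsto\E\log((1+\varrho)\mathcal X^2+(1-\varrho)\mathcal X'^2)$ is even and strictly concave on $[-1,1]$. Hence $\E\log|\mathsf c|$ differs in the two cases.
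\end{proof}

Given $\mu$ and $\phi$, each limit in \eqref{eq:main} is a nonconstant stable law, and so has no atom at $0$. This gives the exact order of magnitude.

\begin{corollary}\label{cor:order}
For every $\beta>0$, both $c_n^{(N)}/w_n$ and its reciprocal are bounded in probability as $n\to\infty$, uniformly in $2n\le N\le\infty$.
\end{corollary}

For $\beta<2$, the upper bound was proved in \cite{NPS} up to a power of $\log n$, either with $N=\infty$ or with $\beta>1$ and $N$ larger than a suitable power of $n$. It was conjectured there that the extra logarithmic factor is unnecessary.

\subsection{Discussion}

We stop the Szeg\H o recurrence at a time $m$ proportional to $n$. The coefficient is then a random linear functional of the polynomial $F_m$ reached at that time. Conditioning of this general kind is familiar from \cite{Harper,NPS,NPSV}. The main new estimate is that the recurrence acts almost independently on disjoint arcs.

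For $\theta\le1$ the mass of $|F_m|^2$ is spread over many arcs, and a central limit theorem follows. For $\theta>1$ it sits on a few microscopic peaks. There we rely on the description of the peaks by Paquette and Zeitouni \cite{PZ}. Their theorem records the squared profile of a peak in a rotating frame, which does not determine its contribution to a Fourier coefficient. We obtain the missing phases, and the scaling property behind the stable law, from two approximate symmetries of $F_m$: rotation of one arc relative to the others, and multiplication by a holomorphic function.

The recent paper \cite{LNPZ} is used only to identify the random measure of \cite{PZ} with $\mathrm{GMC}_1$. Without it, the proof gives \eqref{eq:main} for $\theta>1$ with the measure of \cite{PZ} in place of $\mu$. The scale constant in this phase is an integral over the law of the peaks, which we do not evaluate.

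\begin{question}
Is there a closed formula for $C(\theta,\kappa)$, or for its dependence on $\kappa$, when $\theta>1$?
\end{question}

\subsection{Organization}

Section \ref{sec:szego} expands the Szeg\H o recurrence and bounds the size of $F_m$. Section \ref{sec:dec} proves the decoupling of arcs. Section \ref{sec:gauss} treats $\theta\le1$. Section \ref{sec:cm} proves a Cameron--Martin formula for the Szeg\H o polynomials, and Section \ref{sec:stable} treats $\theta>1$.

Integrals $\int\cdot\,dz$, norms $\|\cdot\|_p$ and Fourier coefficients on $\T$ refer to normalized Lebesgue measure. Constants $c,C>0$ may change from line to line and may always depend on $\theta$.

\section{The Szeg\H o recurrence}\label{sec:szego}

Let $a_1,a_2,\dots$ be independent and rotation invariant, with $\P(|a_k|^2>x)=(1-x)^{k/\theta}$ for $0\le x\le1$. Put $\sigma_k^2=\E|a_k|^2=\theta/(k+\theta)$. Let $\eta$ be independent of them and uniform on $\T$. Define $F_0=\Phi_0=1$ and
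\[
 F_k=F_{k-1}+a_kz\Phi_{k-1},\qquad \Phi_k=z\Phi_{k-1}+\bar a_kF_{k-1}.
\]
The $\Phi_k$ are the monic orthogonal polynomials with Verblunsky coefficients $-a_1,-a_2,\dots$. We have $F_k(z)=\Phi_k^*(z):=z^k\overline{\Phi_k(1/\bar z)}$. The polynomial $F_k$ has no zeros in $\overline\D$, and $B_k=z\Phi_k/F_k$ is a Blaschke product \cite{Simon}. By \cite{KN} we may take
\[
 \chi_N=F_{N-1}+\eta z\Phi_{N-1}.
\]
By \cite[Proposition 3.1]{CN}, both $F_N$ and $\chi_N$ converge to a function $F_\infty=e^{\sqrt\theta G}$, uniformly on compact subsets of $\D$, almost surely and in every $L^p$. We write $\E_m$ and $\P_m$ for conditioning on $a_1,\dots,a_m$.

\subsection{Expansion of the transfer operator}

Let $J$ denote complex conjugation. On $\T$ the recurrence reads $F_v(z)=T_{u,v}(z)F_u(z)$, where $T_{u,v}(z)$ is the real-linear map of $\C$ given by
\begin{equation}\label{eq:T}
 T_{u,v}(z)=(1+a_vz^vJ)\cdots(1+a_{u+1}z^{u+1}J)=\sum_{S\subset(u,v]}a_S\,z^{s(S)}J^{|S|}.
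\end{equation}
For $S=\{k_1>\dots>k_r\}$ we have put $a_S=a_{k_1}\bar a_{k_2}a_{k_3}\cdots$ and $s(S)=k_1-k_2+k_3-\cdots\in[0,k_1]$. The $a_S$ are orthogonal, and $\E a_Sa_{S'}=0$ for nonempty $S,S'$. We call $\sigma_S^2=\E|a_S|^2$ the \emph{weight} of $S$. Rotation invariance of the $a_k$ gives, for real $t$, the equalities of processes
\begin{equation}\label{eq:sym}
 T_{u,v}(e^{\ii t}\,\cdot)\eqd T_{u,v},\qquad e^{-\ii t}\,T_{u,v}\,e^{\ii t}\eqd T_{u,v}.
\end{equation}
It also shows that $|F_m(z)|\eqd\prod_{k\le m}|1+a_k|$ on $\T$, whence
\begin{equation}\label{eq:means}
 \E\|F_m\|_2^2=\prod_{k\le m}(1+\sigma_k^2)\asymp m^\theta,\qquad \E\|F_m\|_1\le Cm^{\theta/4}.
\end{equation}
Since $\E|a_k|^4\le C\sigma_k^4$, Bonami's hypercontractive inequality \cite[Chapter 9]{OD} applies: a linear combination $Y$ of the $a_S$ with $|S|=r$ satisfies $\E|Y|^4\le C^r(\E|Y|^2)^2$.

The first lemma will reduce Theorem \ref{th:main} to the case $\kappa>0$.

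\begin{lemma}\label{lem:unif}
Let $n\ge2$ and $m=\lfloor n/2\rfloor$. For integers $K\ge2$ and $Kn\le N\le\infty$,
\[
 \E_m|c_n^{(N)}-c_n^{(Kn)}|^2\le \frac{C\|F_m\|_2^2}{Kn}.
\]
For $2n\le N<\infty$ we have $\P_m\bigl(|c_n^{(N)}|^2\ge c\|F_m\|_2^2/n\bigr)\ge c$. The constants depend only on $\theta$.
\end{lemma}
\begin{proof}
By Fatou's lemma we may take $N$ finite. In this proof put $a_N=\eta$ and $\sigma_N=1$, so that
\[
 c_n^{(N)}=\sum_{S\subset(m,N]}a_S\,\widehat{J^{|S|}F_m}(n-s(S)).
\]
Only sets with $n/2\le s(S)\le3n/2$ contribute. Split such a set into \emph{groups}: the pairs $(k_1,k_2),(k_3,k_4),\dots$, and possibly a last single index. Then $s(S)$ is the sum of the sizes of the groups, where the size of a pair is its difference and the size of a single index is its value. So every size is at most $3n/2$.

The pairs of a given size have total weight at most $C\sum_{k>m}k^{-2}+C/m\le C/n$, where the second term accounts for the index $N$. A single index also has weight at most $C/n$. A group whose top index is at least $Kn$ is a pair with lower index at least $Kn/4$, and for these the bound improves to $C/(Kn)$. Summing over the sizes gives total weights at most $C$ and $C/K$ respectively.

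Given $s(S)$ and all groups but the lowest, the size of the lowest is determined. Thus the sets with $|S|=r$ and a given value of $s(S)$ have total weight at most $C^r/(n\lceil r/2\rceil!)$. There is an extra factor $1/K$ if we require $\max S\ge Kn$. The terms with $\max S<Kn$ are common to $c_n^{(N)}$ and $c_n^{(Kn)}$, so orthogonality gives the first claim.

Hypercontractivity, summed over $r$, gives $\E_m|c_n^{(N)}|^4\le C\|F_m\|_2^4/n^2$. The sets $\{n+j\}$ with $0\le j\le m$ give $\E_m|c_n^{(N)}|^2\ge c\|F_m\|_2^2/n$. The Paley--Zygmund inequality proves the second claim.
\end{proof}

Now suppose that $m\le n/2$ and that $N/m$ is bounded. With $T=T_{m,N-1}$ and $f\in L^2(\T)$, define
\[
 X_l(f)=\int z^{-l}\,(T(z)-1)f(z)\,dz,\qquad L(f)=X_n(f)+\eta\,\overline{X_{N-n}(f)} .
\]
Since $\deg F_m<n$,
\begin{equation}\label{eq:cL}
 c_n^{(N)}=L(F_m).
\end{equation}
Let $p_0(s)$ and $p_1(s)$ be the total weights of the nonempty sets $S\subset(m,N)$ with $s(S)=s$ and with $|S|$ even and odd respectively. For deterministic $f$, orthogonality gives $\E X_l(f)X_{l'}(f)=0$ and
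\begin{equation}\label{eq:cov}
 \E X_l(f)\overline{X_{l'}(f)}=\sum_j\bigl(p_0(l-j)+p_1(l'+j)\bigr)\,\hat f(j)\,\overline{\hat f(j+l'-l)} .
\end{equation}
The top index of $S$ is determined by $s(S)$ and the other indices. So the sets with $|S|=r$ contribute at most $C^r/(m\,r!)$ to $p_0(s)+p_1(s)$. With hypercontractivity this yields
\begin{equation}\label{eq:L24}
 \E|X_l(f)|^2\le C\|f\|_2^2/m,\qquad \E|X_l(f)|^4\le C\|f\|_2^4/m^2,
\end{equation}
where $C$ depends on the bound for $N/m$.

\subsection{Fractional moments}

Let $H$ be a nonvanishing continuous function on a compact space with a finite measure $\omega$, and let $|B|\le1$ there. Then for $p,q>0$,
\begin{equation}\label{eq:jensen}
 \E\Bigl(\int|H(1+a_kB)|^p\,d\omega\Bigr)^q\ge\Bigl(\int|H|^p\,d\omega\Bigr)^q .
\end{equation}
Indeed, by Jensen's inequality the logarithm of the ratio of the two integrals is at least an average of $p\log|1+a_kB|$, and this has mean zero.

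\begin{lemma}\label{lem:size}
Put $U_m=F_m/(mw_m)$. Suppose that $p=2$, or that $\theta>1$ and $p>\alpha$. Then for some $q\in(0,\frac12]$,
\[
 \sup_{m\ge2}\E\bigl(m\|U_m\|_p^p\bigr)^q<\infty .
\]
\end{lemma}
\begin{proof}
For $\theta<1$ use \eqref{eq:means}. Otherwise let $\gamma=p\sqrt\theta/2\ge1$. Let $(S_v)$ be a binary branching random walk with centred Gaussian steps of variance $2\log2$, and put
\[
 Z_h=h^{b}\sum_{|v|=h}e^{\gamma(S_v-2h\log2)},\qquad b=\tfrac12\ \text{ if }\gamma=1,\qquad b=\tfrac{3\gamma}2\ \text{ if }\gamma>1.
\]
The family $(Z_h)_{h\ge1}$ is tight, by \cite{AS} for $\gamma=1$ and by \cite{Madaule} for $\gamma>1$.

Tightness implies a uniform polynomial tail. With probability at least $\frac12$, all particles of generation $j$ lie above $-Cj$. On that event $Z_{h+j}$ is at least $e^{-C'j}$ times the maximum of $2^j$ independent copies of $Z_h$. So $\P(Z_h>t)\ge2^{-j}$ implies $\P(Z_{h+j}>e^{-C'j}t)\ge\frac14$, which forces $t\le Ce^{C'j}$. Hence $\sup_h\E Z_h^q<\infty$ for small $q$.

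Take $r=e^{-1/m}$ and $h=\lfloor\log_2m\rfloor$, and place the particles of generation $h$ on the dyadic arcs of $\T$. The field $2\Re G(re^{\ii\vartheta})$ has covariance $-2\log|1-r^2e^{\ii(\vartheta-\vartheta')}|$. This is at least the covariance of the walk minus a constant, and the variances agree up to $O(1)$. Since $|F_\infty|^p=e^{2\gamma\Re G}$, Kahane's convexity inequality \cite{Kahane} for the concave function $x^q$ gives
\[
 \E\Bigl(\frac{m\,\|F_\infty(r\,\cdot)\|_p^p}{(mw_m)^p}\Bigr)^q\le C\,\E Z_h^q .
\]
By \eqref{eq:jensen}, the left side does not increase when $F_\infty$ is replaced by $F_m$. Finally $|1-r\zeta|\ge r|1-\zeta|$ for $|\zeta|\le1$, so factorizing $F_m$ gives $|F_m(rz)|\ge e^{-1}|F_m(z)|$ on $\T$.
\end{proof}

\section{Decoupling of arcs}\label{sec:dec}

In this section $I_1,\dots,I_b$ are fixed disjoint closed arcs of $\T$, and constants may depend on them.

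\begin{lemma}[Decoupling]\label{lem:dec}
Fix $K>1$ and $\delta\in(0,1)$. For $u<v\le Ku$ there is a coupling of copies $T,T^1,\dots,T^b$ of $T_{u,v}$ in which $T^1,\dots,T^b$ are independent and
\[
 \E\|T(z)-T^j(z)\|^2\le Cu^{\delta-1}\qquad\text{for all }z\in I_j .
\]
\end{lemma}
\begin{proof}
We can realize $a_k=\frac{g_k}{|g_k|}(1-e^{-\theta|g_k|^2/k})^{1/2}$ with independent standard complex normal $g_k$. Then $\E a_k\bar g_k=\sigma_k(1-O(k^{-2}))$. Replacing each $a_k$ by $\sigma_kg_k$ therefore changes $a_S$ by a variable with second moment $O(\sigma_S^2/u)$. These changes are orthogonal for different $S$, and $\sum_S\sigma_S^2\le C$. So it suffices to prove the estimate with $\sigma_kg_k$ in place of $a_k$.

Choose smooth real functions $\rho_1,\dots,\rho_b$ on $\T$ with $\sum_l\rho_l^2=1$ and $\rho_l=1$ on $I_l$. Let $g^1,\dots,g^b$ be independent two-sided sequences of independent standard complex normal variables, and set
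\[
 g_k=\sum_{l=1}^b\sum_{p\in\Z}\hat\rho_l(p)\,g^l_{k-p}.
\]
The $g_k$ are again independent and standard, because $\sum_l\rho_l^2=1$. We build $T$ from $g$ and $T^j$ from $g^j$.

Fix $z\in I_j$. The term of degree $r$ in \eqref{eq:T} is $Y_rJ^r$, where
\[
 Y_r=\sum_{k\in\Z^r}W(k)\,z^{k_1-k_2+\cdots}\,g_{k_1}\bar g_{k_2}\cdots,\qquad W(k)=\sigma_{k_1}\cdots\sigma_{k_r}\mathbf 1\{v\ge k_1>\dots>k_r>u\}.
\]
Define $Y_r^j$ in the same way from $g^j$. With $e_t$ the $t$-th unit vector and norms in $\ell^2(\Z^r)$,
\begin{equation}\label{eq:W}
 \|W\|^2\le \frac{C^r}{r!},\qquad \|W(\cdot+e_t)-W\|^2\le\frac{C^r}{u\,r!}.
\end{equation}
To see the second bound, note that $W$ changes by a factor $1+O(1/u)$ unless the indicator changes. If the indicator changes, the other coordinates leave at most two values for $k_t$, and $\sigma_{k_t}^2\le C/u$.

The indices in each monomial of $Y_r$ are distinct, so the monomial is a Wick product. The Wick product has norm $\sqrt{r!}$ as a map from the $r$-th tensor power of the Gaussian space into $L^2$. Replace $g$ by $g^j$ in one tensor factor at a time, and put $\varphi_l=\rho_l-\mathbf 1_{l=j}$. The other factors are isometric images of $\ell^2(\Z)$, so
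\[
 \bigl(\E|Y_r-Y_r^j|^2\bigr)^{1/2}\le\sqrt{r!}\,\sum_{t=1}^r\sum_{l=1}^b\Bigl\|\sum_{p\in\Z}\hat\varphi_l(p)z^p\,W(\cdot+pe_t)\Bigr\| .
\]
Now $\sum_p\hat\varphi_l(p)z^p=\varphi_l(z)=0$, so we may replace $W(\cdot+pe_t)$ by $W(\cdot+pe_t)-W$. As $\sum_p|p\,\hat\varphi_l(p)|<\infty$, the second bound in \eqref{eq:W} gives $\E|Y_r-Y_r^j|^2\le C^r/u$. The first gives $\E|Y_r-Y_r^j|^2\le C^r/r!$. Hence $\E|Y_r-Y_r^j|^2\le C^ru^{\delta-1}(r!)^{-\delta}$, and the square roots are summable in $r$.
\end{proof}

Apply the lemma to $T_{m,N-1}$ with $N/m$ bounded, and define $X_l^j$ and $L^j$ from $T^j$ and the same $\eta$. Minkowski's inequality gives
\begin{equation}\label{eq:decX}
 \E|X_l(f)-X_l^j(f)|^2\le Cm^{\delta-1}\|f\|_1^2\qquad\text{if $f$ is supported in }I_j .
\end{equation}

Applying the lemma on all scales shows that the arcs can be rotated separately through small angles. This will dispose of the factor $z^{N-2n}$ however slowly $N-2n$ grows.

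\begin{proposition}[Local rotation]\label{prop:rot}
Let $\theta>0$, and let $t_j=t_j(m)\to0$ for $1\le j\le b$. There are couplings of $U_m$ with a copy $U_m'$ of itself such that, for each $j$,
\[
 m\int_{I_j}|U_m'(z)-U_m(e^{\ii t_j}z)|^2\,dz\to0\quad\text{in probability}.
\]
\end{proposition}
\begin{proof}
Choose disjoint closed arcs $I_j^+$ containing the $I_j$ in their interiors. Fix $k$ and cut $(k,m]$ into blocks at the points $u_h=2^hk$. On each block, independently of the other blocks and of $F_k$, take the operators $T_h,T_h^1,\dots,T_h^b$ of Lemma \ref{lem:dec} for the arcs $I_j^+$, with $\delta=\frac12$. Let $\mathbf T$ and $\mathbf T^j$ be the ordered products over $h$. Then $F_m=\mathbf TF_k$ and
\[
 F_m-\mathbf T^jF_k=\sum_hA_h(T_h-T_h^j)H_h,\qquad A_h=\prod_{h'>h}T_{h'},\qquad H_h=\prod_{h'<h}T^j_{h'}\;F_k .
\]
Given $A_h$ and $H_h$, the squared $L^2(I_j^+)$ norm of the $h$-th term has mean at most $Cu_h^{-1/2}V_h$, where $V_h=\int\|A_h\|^2|H_h|^2dz$.

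Take $q$ from Lemma \ref{lem:size} with $p=2$. Apply \eqref{eq:jensen} to each factor of $T_h$, with $\omega=\|A_h\|^2dz$. Then use the inequality $\|A\|^2|x|^2\le|Ax|^2+|A(\ii x)|^2$, valid for real-linear $A$. This gives
\[
 \E V_h^q\le\E\Bigl(\int\|A_h\|^2|T_hH_h|^2dz\Bigr)^q\le\E\|A_hT_hH_h\|_2^{2q}+\E\|A_h(\ii T_hH_h)\|_2^{2q}.
\]
By \eqref{eq:sym}, both terms on the right equal $\E\|F_m\|_2^{2q}\le C(mw_m^2)^q$. Since $2q\le1$, we can sum over $h$ to obtain
\begin{equation}\label{eq:duhamel}
 \E\|F_m-\mathbf T^jF_k\|^{2q}_{L^2(I_j^+)}\le Ck^{-q/2}(mw_m^2)^q .
\end{equation}

The $\mathbf T^j$ are independent of each other and of $F_k$. By \eqref{eq:sym}, replacing each $\mathbf T^j$ by $\mathbf T^j(e^{\ii t_j}\cdot)$ leaves their joint law with $F_k$ unchanged. So we can adjoin a copy $F_m'$ of $F_m$ that satisfies \eqref{eq:duhamel} with the rotated operators. It remains to note that
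\[
 \bigl\|\mathbf T^j(e^{\ii t_j}\cdot)\bigl(F_k-F_k(e^{\ii t_j}\cdot)\bigr)\bigr\|_2^2\le\Bigl\|\frac{F_k}{F_k(e^{\ii t_j}\cdot)}-1\Bigr\|_\infty^2\int\|\mathbf T^j\|^2|F_k|^2dz .
\]
For fixed $k$ the first factor tends to zero. The second is $O(mw_m^2)$ in probability, by the argument used for $V_h$. Letting $k$ tend to infinity slowly enough with $m$ proves the proposition.
\end{proof}

\section{The subcritical and critical phases}\label{sec:gauss}

Throughout this section $\theta\le1$. Put $\ell_m=\sqrt{\log m}$ if $\theta=1$, and $\ell_m=1$ otherwise.

\subsection{The mass of the Szeg\H o polynomials}

For $\theta<1$ the next lemma is contained in \cite{LN}. We give a short proof that includes $\theta=1$. The idea of comparing with a circle of smaller radius comes from \cite{CN,LN}.

\begin{lemma}\label{lem:mass}
The measures $\mu_m=\ell_m|F_m|^2dz/\E\|F_m\|_2^2$ converge weakly to $\mu$ in probability.
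\end{lemma}
\begin{proof}
Fix a continuous $g$ with $|g|\le1$ and a small $\eps>0$. Put $r=e^{-\eps/m}$ and
\[
 Y_m=\ell_m\int g(z)|F_\infty(rz)|^2dz\,\Big/\,\E|F_\infty(r)|^2 .
\]
By \eqref{eq:gmc}, $Y_m\to\mu(g)$ in probability.

For $|z|=r$ and $k\ge m$, the pair $(\E_m|F_k(z)|^2,\E_m|\Phi_k(z)|^2)$ obeys a linear recursion with nonnegative deterministic coefficients. Hence $\E_m|F_\infty(z)|^2=A|F_m(z)|^2+A'|\Phi_m(z)|^2$, with $A,A'\ge0$ depending only on $m$ and $r$. A polynomial $P$ of degree at most $m$ satisfies $\|P(r\,\cdot)-P\|_2\le\eps\|P\|_2$, and $|\Phi_m|=|F_m|$ on $\T$. Therefore
\[
 \E_m\int g|F_\infty(r\,\cdot)|^2dz=(A+A')\Bigl(\int g|F_m|^2dz+O(\eps)\|F_m\|_2^2\Bigr).
\]
Taking expectations with $g=1$ evaluates $A+A'$, and we get
\begin{equation}\label{eq:EY}
 \E_mY_m=\mu_m(g)+O(\eps)\mu_m(\T).
\end{equation}

For $|z|=r$ let $x_k=\E_m|F_k(z)|^4$ and $y_k=\E_m|F_k(z)\,z\Phi_k(z)|^2$. The recurrence and the bound $|B_k|\le1$ give $y_m\le x_m$ and
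\[
 x_k\le x_{k+1}\le x_k+5\sigma_{k+1}^2y_k,\qquad y_{k+1}\le r^2(y_k+5\sigma_{k+1}^2x_k).
\]
Thus $y_k/x_k\le r^{2(k-m)}+C\sum_{m\le j<k}r^{2(k-j)}/j\le C_\eps m/k$. It follows that $x_{k+1}\le(1+C_\eps m/k^2)x_k$, and so $\sup_kx_k\le C_\eps x_m$. By Minkowski's inequality, $\E_mY_m^2\le C_\eps\mu_m(\T)^2$.

Choose variables $Y_m'$, measurable with respect to $a_1,\dots,a_m$, that converge to $\mu(g)$ in probability. On the events $\{\mu_m(\T)+|Y_m'|\le R\}$, the differences $Y_m-Y_m'$ are bounded in $L^2$ and tend to zero in probability, hence in $L^1$. The masses $\mu_m(\T)$ are tight by Lemma \ref{lem:size}. So $\E_mY_m\to\mu(g)$ in probability. Now use \eqref{eq:EY} and let $\eps\to0$.
\end{proof}

\subsection{A conditional central limit theorem}

Suppose that $N\le Kn$ for a fixed $K$. Fix $\eps\in(0,\frac14]$ and take $m=\lfloor\eps n\rfloor$. For deterministic $f$ put
\[
 V(f)=\E|X_n(f)|^2+\E|X_{N-n}(f)|^2,\qquad Q(f)=\E X_n(f)\overline{X_{N-n}(f)} .
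\]
Given $\eta$, the variable $L(f)$ is centred, $|L(f)|^2$ has mean $V(f)$, and $L(f)^2$ has mean $2\eta Q(f)$.

\begin{lemma}\label{lem:clt}
For each $\xi\in\C$, in probability,
\[
 \E\bigl(e^{\ii\Re(\bar\xi c_n^{(N)})/w_n}\,\big|\,F_m,\eta\bigr)-\exp\Bigl(-\frac{|\xi|^2V(F_m)+2\Re(\bar\xi^2\eta\, Q(F_m))}{4w_n^2}\Bigr)\to0 .
\]
If $N-2n\to\infty$, then also $Q(F_m)/w_n^2\to0$ in probability.
\end{lemma}
\begin{proof}
Take disjoint closed arcs $I_1,\dots,I_b$, let $I_0$ be the rest of $\T$, and put $f_j=F_m\mathbf 1_{I_j}$. Use \eqref{eq:L24} for $f_0$. For the other $f_j$ use \eqref{eq:decX} with $\delta=\theta/4$, noting from \eqref{eq:means} that $m^{\delta-1}\|F_m\|_1^2=o(w_n^2)$ in probability. For $l=n$ and $l=N-n$ we find
\begin{equation}\label{eq:approx}
 w_n^{-2}\,\E_m\Bigl|X_l(F_m)-\sum_{j=1}^bX_l^j(f_j)\Bigr|^2\le C\mu_m(I_0)+o(1)
\end{equation}
in probability, where $C$ does not depend on the arcs.

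Given $F_m$ and $\eta$, the variables $L^j(f_j)/w_n$ are independent and centred. By \eqref{eq:L24} their third absolute moments are at most $C\mu_m(I_j)^{3/2}$. By Lindeberg's estimate, the characteristic function of their sum at $\xi$ is within $C|\xi|^3\sum_j\mu_m(I_j)^{3/2}$ of the Gaussian one with the same covariance. By \eqref{eq:approx}, both the characteristic function and the covariance are close to those of $L(F_m)/w_n$. Let $n\to\infty$, using Lemma \ref{lem:mass}. Then refine the arcs so that $\mu(I_0)$ and $\max_j\mu(I_j)$ tend to zero in probability, which is possible as $\mu$ has no atoms. This proves the first claim.

By \eqref{eq:approx}, $Q(F_m)/w_n^2$ is close in the same sense to $\sum_jq_j$, where $q_j=Q(f_j)/w_n^2$ and $|q_j|\le C\mu_m(I_j)$. By \eqref{eq:cov},
\[
 Q(f(e^{\ii t}\cdot))=e^{-\ii(N-2n)t}Q(f).
\]
Given signs $e_j$, apply Proposition \ref{prop:rot} with $t_j=0$ if $e_j=1$ and $t_j=\pi/(N-2n)$ if $e_j=-1$. The form $Q$ is continuous in the sense of \eqref{eq:L24}, and the $\mu_m$-mass near the endpoints of the arcs is negligible. So the laws of $\sum_jq_j$ and $\sum_je_jq_j$ are asymptotically the same. Averaging over all choices of signs gives
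\[
 \limsup_{n\to\infty}\E\min\Bigl(1,\Bigl|\sum_jq_j\Bigr|^2\Bigr)\le\E\min\Bigl(1,C\sum_j\mu(I_j)^2\Bigr).
\]
The right side tends to zero as the arcs are refined.
\end{proof}

\subsection{The covariance}

\begin{proof}[Proof of Theorem \ref{th:main} for $\theta\le1$]
We use the formula of \cite{Haake},
\begin{equation}\label{eq:haake}
 \E|c_n^{(N)}|^2=\binom Nn\frac{\Gamma(n+\theta)\Gamma(N-n+\theta)}{\Gamma(\theta)\Gamma(N+\theta)}\sim v\,n^{\theta-1},\qquad v=\frac{(1-\kappa)^{\theta-1}}{\Gamma(\theta)} .
\end{equation}
First let $\kappa>0$, so that $N\le Kn$. In this proof constants may depend on $K$ but not on $\eps$. Put $\Sigma=\prod_{m<k<N}(1+\sigma_k^2)$. Removing the top index of $S$ gives, for $e=0,1$,
\[
 p_e(s)=\sum_{S'}\sigma_{S'}^2\,\sigma^2_{s+s(S')}\,\mathbf 1\{\max S'<s+s(S')<N\}.
\]
Here $S'\subset(m,N)$ has parity opposite to $e$, and $\max\emptyset=m$. In particular $p_e(s)\le\theta\Sigma/s$. We claim that
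\begin{equation}\label{eq:lip}
 |p_e(s+1)-p_e(s)|\le C\Sigma/n^2\qquad\text{for }n/2\le s\le N-n/2 .
\end{equation}
When $s$ increases by one, the factor $\sigma^2_{s+s(S')}$, which is $O(1/n)$, changes by $O(n^{-2})$. The indicator changes in only two cases. In the first, $s(S')=N-s-1$, and such sets have total weight $O(\Sigma/n)$. In the second, $S'$ consists of a set $S''$ with $s(S'')=s$ and a top index $k>s$. Such sets have total weight at most $(p_0(s)+p_1(s))\sum_{n/2<k<N}\sigma_k^2=O(\Sigma/n)$. This proves \eqref{eq:lip}.

The Fourier coefficients of $F_m$ are supported in $[0,\eps n]$. So \eqref{eq:cov} and \eqref{eq:lip} give
\[
 V(F_m)=\bigl(V(1)+O(\eps\Sigma/n)\bigr)\|F_m\|_2^2 .
\]
If $d<\infty$, they also give, for large $n$,
\[
 2Q(F_m)=V(1)\int z^d|F_m|^2dz+O(\eps\Sigma/n)\|F_m\|_2^2 .
\]
Now $\E V(F_m)=\E|c_n^{(N)}|^2$, and $\Sigma\,\E\|F_m\|_2^2\le Cn^\theta$ by \eqref{eq:means}. Taking expectations in the first formula and using \eqref{eq:haake}, we find $V(1)\,\E\|F_m\|_2^2=(v+O(\eps))n^{\theta-1}$ for large $n$. Since $w_n^2\sim n^{\theta-1}/\ell_m$,
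\[
 \frac{V(F_m)}{w_n^2}=(v+O(\eps))\mu_m(\T),\qquad \frac{2Q(F_m)}{w_n^2}=v\int z^d\mu_m(dz)+O(\eps)\mu_m(\T)\quad\text{if }d<\infty .
\]
Insert these in Lemma \ref{lem:clt}, whose second part covers $d=\infty$. Let $n\to\infty$ using Lemma \ref{lem:mass}, and then let $\eps\to0$. The characteristic function of $c_n^{(N)}/w_n$ tends to
\[
 \E\exp\Bigl(-\frac v4\int\bigl(|\xi|^2+\mathbf 1_{d<\infty}\,\Re(\bar\xi^2\eta z^d)\bigr)\,\mu(dz)\Bigr).
\]
This is \eqref{eq:main} with $C(\theta,\kappa)=v/2$.

Now let $\kappa=0$. By Lemmas \ref{lem:unif} and \ref{lem:size}, $(c_n^{(N)}-c_n^{(Kn)})/w_n$ tends to zero in probability as $n\to\infty$ and then $K\to\infty$. Since $C(\theta,1/K)\to C(\theta,0)$, the result follows.
\end{proof}

\section{A Cameron--Martin formula for the Szeg\H o polynomials}\label{sec:cm}

Write $\G=\log F_\infty=\sum_j\G_jz^j$. Let $h=\sum_{j\ge1}h_jz^j$ be holomorphic near $\overline\D$, and put $\langle\G,h\rangle=\sum_jj\,\G_j\bar h_j$. The law of $\G+h$ has density
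\[
 R_h=\exp\bigl((2\Re\langle\G,h\rangle-\langle h,h\rangle)/\theta\bigr)
\]
with respect to that of $\G$. For $h=\log(1-\bar\zeta z)$ this is $(1-|\zeta|^2)^{\beta/2}|F_\infty(\zeta)|^{-\beta}$. We need a version of this fact that controls $F_m$ on the circle itself.

\begin{proposition}\label{prop:cm}
Let $0<|\zeta|<1$ and $h=\log(1-\bar\zeta z)$. There is a sequence $(a_k')$, a measurable function of $(a_k)$, whose law has density $R_h$ with respect to the law of $(a_k)$, and whose polynomials satisfy
\[
 F_m'/F_m\to e^h\quad\text{uniformly on }\overline\D,\text{ almost surely}.
\]
\end{proposition}
\begin{proof}
Let $\varsigma$ be the orthogonality measure of the $\Phi_k$. Let $(a_k')$ be the sequence attached to the probability measure proportional to $|z-\zeta|^{-2}\varsigma$. We use standard facts on orthogonal polynomials from \cite[Chapters 1 and 2]{Simon}.

\emph{Step 1: a change of variables in degree $k$.} Let $\Omega_k$ be the set of monic polynomials of degree $k$ with all zeros $z_j$ in $\D$, with Lebesgue measure on the coefficients. The map $(\Phi,a)\mapsto P=z\Phi+\bar a\Phi^*$ is a bijection from $\Omega_k\times\D$ to $\Omega_{k+1}$. Its real Jacobian is $(1-|a|^2)^k$. Indeed $P(0)=\bar a$, and for fixed $a$ the linear part of the map on the other coefficients has eigenvalues $1\pm|a|$, each $k$ times. We also have the classical identity
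\[
 \Delta(\Phi_k):=\prod_{j,l}(1-z_j\bar z_l)=\prod_{j\le k}(1-|a_j|^2)^j .
\]
So $\Phi_k$ has density proportional to $\Delta^{\beta/2-1}$ on $\Omega_k$. This density is due to Killip and Kozhan \cite{KK}.

For $\Phi\in\Omega_k$ put $B=z\Phi/\Phi^*$ and choose $\bar a=-B(\zeta)$. This is the unique choice for which $P(\zeta)=0$. So $P=(z-\zeta)\Psi$ defines a bijection $\tau:\Phi\mapsto\Psi$ of $\Omega_k$. To find its Jacobian, let $\zeta$ vary too. The map $(\Phi,\zeta)\mapsto P$ has Jacobian $(1-|a|^2)^k|B'(\zeta)|^2$. The map $(\Psi,\zeta)\mapsto P$ has Jacobian $|\Psi(\zeta)|^2$, and $\Psi(\zeta)=P'(\zeta)=\Phi^*(\zeta)B'(\zeta)$. Hence $\tau$ has Jacobian $(1-|a|^2)^k|\Phi^*(\zeta)|^{-2}$. Moreover,
\begin{gather*}
 \Delta(\Phi)(1-|a|^2)^{k+1}=\Delta(P)=\Delta(\Psi)\,|\Psi^*(\zeta)|^2(1-|\zeta|^2),\\
 (1-|\zeta|^2)\Psi^*(\zeta)=P^*(\zeta)=(1-|a|^2)\Phi^*(\zeta).
\end{gather*}
Combining these, the law of $\tau^{-1}\Phi_k$ has the following density with respect to the law of $\Phi_k$:
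\begin{equation}\label{eq:RN}
 (1-|\zeta|^2)^{\beta/2-1}\,|F_k(\zeta)|^{-\beta}\,\Theta_k,\qquad \Theta_k=(1-|B_k(\zeta)|^2)^{\beta(k-1)/2+1}\in[0,1].
\end{equation}

\emph{Step 2: the limit $k\to\infty$.} By the Bernstein--Szeg\H o theorem, the normalized measures $|\Phi_k|^{-2}dz$ converge weakly to $\varsigma$, and $\tau^{-1}\Phi_k$ is the monic orthogonal polynomial of degree $k$ for $|(z-\zeta)\Phi_k|^{-2}dz$. So any fixed number of the recurrence coefficients of $\tau^{-1}\Phi_k$ converge to the corresponding $a_j'$.

The factor $|F_k(\zeta)|^{-\beta}$ converges in $L^1$ to $|F_\infty(\zeta)|^{-\beta}$. Indeed $\log|F_k|$ is harmonic and vanishes at $0$. Harnack's inequality therefore bounds $|F_k(\zeta)|^{-1}$ by a power of the maximum of $|F_k|$ on a larger circle inside $\D$, and that maximum has bounded moments.

Next, $B_{j+1}(\zeta)$ is obtained from $B_j(\zeta)$ by a disc automorphism depending on $a_{j+1}$, followed by multiplication by $\zeta$. This contracts hyperbolic distances by the factor $|\zeta|$, and $|B_j(\zeta)|\le|\zeta|$. So $\Theta_k$ is within $O(k|\zeta|^{k/2})$ of a function of $(a_j)_{j>k/2}$.

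By \eqref{eq:RN}, for every bounded continuous function $H$ of finitely many coefficients,
\[
 \E H(a')=c_k\,\E\bigl(H(a)|F_\infty(\zeta)|^{-\beta}\bigr)+o(1),\qquad c_k=(1-|\zeta|^2)^{\beta/2-1}\E\Theta_k .
\]
Taking $H=1$ identifies $\lim c_k$, and shows that the density is $R_h$.

\emph{Step 3: comparison on the circle.} This is a simple case of the comparative asymptotics of \cite{MNT}. Almost surely $a_k\to0$, so $a_k'\to0$ by absolute continuity. The recursion for the Blaschke products then gives $b:=\Phi'_{m+1}(\zeta)/F'_{m+1}(\zeta)\to0$, where primes now refer to the sequence $(a_k')$. Christoffel's formula for multiplying a measure by $|z-\zeta|^2$, with the Christoffel--Darboux formula for the kernel, reads
\[
 (z-\zeta)\Phi_m(z)=\Phi'_{m+1}(z)-b\,\frac{1-|\zeta|^2}{1-|b|^2}\cdot\frac{F'_{m+1}(z)-\bar b\,\Phi'_{m+1}(z)}{1-\bar\zeta z}.
\]
On $\T$ the right side is $(1+o(1))\Phi'_{m+1}$ uniformly. Hence $(1-\bar\zeta z)F_m=(1+o(1))F'_{m+1}=(1+o(1))F_m'$ on $\T$, and the maximum principle extends this to $\overline\D$.
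\end{proof}

\section{The supercritical phase}\label{sec:stable}

Now $\theta>1$, so $\alpha=2/\sqrt\theta<2$. Take $m=\lfloor n/2\rfloor$ and write $U=U_m$. Until the last paragraph of the section we assume $\kappa>0$. A \emph{Cox process} with random intensity $\Lambda$ is a point process that, given $\Lambda$, is Poisson with intensity $\Lambda$.

\subsection{The point process of peaks}

We use the following two results from \cite[Section 1]{PZ}, in the case $\sigma=1$ of that paper. They are stated there for a finite, nonzero, nonatomic random measure $\mathcal D_\infty$. By \cite{LNPZ} this measure is a constant multiple of $\mu=\mathrm{GMC}_1$.

\begin{theorem}[Paquette and Zeitouni]\label{th:PZ}
\leavevmode
\begin{enumerate}
\item[(i)] There is $c_0>0$ such that $\P(\|U\|_\infty\le t)\to\E\exp(-c_0\M t^{-\alpha})$ for all $t>0$.
\item[(ii)] Cut $\T$ into consecutive blocks of length $2\pi k/m$ with right endpoints $t_j$, and put
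\[
 D_j(x)=e^{-\ii(m+1)t_j}\,U(e^{\ii(t_j+x/m)})^2,\qquad x\in[-2\pi k,0].
\]
There are deterministic measures $\nu_k$ on $C([-2\pi k,0])$ with the following property. Fix $A,\delta>0$. Restrict both $\sum_j\delta_{(t_j,D_j)}$ and a Cox process with intensity $\mu\otimes\nu_k$ to the set $\{e^{-A}\le\|D\|_\infty\le e^A\}$. If $k$ is large and then $m$ is large, the two restrictions can be coupled so that, with probability at least $1-\delta$, their points are matched one to one within distance $\delta$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:cluster}
Given $\eps,\delta>0$, there is $R$ such that for large $m$ the following holds with probability at least $1-\delta$. The function $x\mapsto U(e^{\ii x/m})$ is bounded by $R$ and is $R$-Lipschitz. The set $\{|U|>\eps\}$ is covered by at most $R$ arcs of length at most $R/m$, at mutual distances at least $1/R$.
\end{lemma}
\begin{proof}
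The first assertion follows from (i) and Bernstein's inequality. Choose $A$ so large that $e^{-A}<\eps^2$ and that $\|U\|_\infty^2\le e^A$ with high probability. On that event, each block with $\|D_j\|_\infty\ge e^{-A}$ contributes at least $c(A)>0$ to $m\|U\|_2^2$. By Lemma \ref{lem:size}, the number of such blocks is with high probability at most some $R_1$ that does not depend on $k$.

In the Cox process, given $\mu$ and the number of points, the locations are independent with the nonatomic law $\mu/\M$. So there is $\rho>0$, again independent of $k$, such that it is unlikely to have at most $R_1$ points with two of them within distance $\rho$. Now fix a large $k$ and apply (ii).
\end{proof}

Call $t$ a \emph{summit} if it maximizes $|U(e^{\ii\,\cdot})|$ on $[t-m^{-1/2},t+m^{-1/2}]$. In case of ties at that distance, keep only one summit. To a summit attach the function $f(x)=U(e^{\ii(t+x/m)})(1-|x|/\sqrt m)_+$. Move the origin to the barycentre $x_0$ of $(|f|-\frac12\|f\|_\infty)_+$. This gives a \emph{centred profile} $f$ and a location $\vartheta=t+x_0/m$. Let $\Pi_m$ be the point process of the quadruples
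\[
 (\vartheta,f,\omega,\omega'),\qquad\omega=e^{\ii n\vartheta},\qquad\omega'=e^{\ii(N-2n)\vartheta},
\]
with $f$ in the space $C_0(\R)$ of continuous functions vanishing at infinity. We call $\|f\|_\infty$ the \emph{height} of a point. Convergence of point processes is tested on bounded continuous functions that vanish for small heights.

By Lemma \ref{lem:cluster} and the Arzel\`a--Ascoli theorem, $(\Pi_m)$ is tight. Pass to a subsequence along which
\[
 (\G,\Pi_m)\overset d\longrightarrow(\G,\Pi),\qquad \Pi=\sum_j\delta_{y_j},\qquad y_j=(\vartheta_j,f_j,\omega_j,\omega_j').
\]
The $\vartheta_j$ are distinct. The $f_j$ extend to entire functions, being limits of uniformly bounded functions of exponential type at most one. By Lemma \ref{lem:size} and Fatou's lemma, $\sum_j\|f_j\|^2_{L^2(\R)}<\infty$.

Centring is continuous in the supremum norm on profiles confined as in Lemma \ref{lem:cluster}. We therefore have the following \emph{stability property}. Suppose that $U'$ also satisfies the conclusion of Lemma \ref{lem:cluster}, and that $U'-gU\to0$ uniformly on an arc in probability, with $g$ continuous and nonvanishing. Then, in the interior of that arc, the points of $U'$ are asymptotically those of $U$ with $f$ replaced by $g(e^{\ii\vartheta})f$. Their locations differ by $o(1/m)$, so the marks $\omega,\omega'$ agree in the limit. We denote this operation on point processes by $\Pi\mapsto g\Pi$.

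Let $\mathcal Y$ be the space $C_0(\R)$ modulo translations and unimodular constants, with the quotient of the supremum metric. Write $[f]$ for the class of $f$.

\begin{lemma}\label{lem:cox}
The process $\Xi=\sum_j\delta_{(\vartheta_j,[f_j^2])}$ is a Cox process with intensity $\mu\otimes\nu$, where $\nu$ depends only on $\theta$. The heights larger than $t$ have $\nu$-measure $c_0t^{-\alpha}$.
\end{lemma}
\begin{proof}
Extend functions on $[-2\pi k,0]$ to $\R$ by linear interpolation to zero on the two adjacent unit intervals. This defines a $1$-Lipschitz map into $\mathcal Y$. Fix $\eps>0$. The law of $U$ is rotation invariant. So, with probability tending to one as $m\to\infty$ and then $k\to\infty$, each covering arc in Lemma \ref{lem:cluster} lies inside a single block. The blocks with $\|D_j\|_\infty>\eps^2$ then correspond to the points of $\Pi_m$ of height above $\eps$, and $[D_j]$ is within $2\eps^2+o(1)$ of the corresponding $[f^2]$.

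As $\eps$ is arbitrary, (ii) shows that the images of the Cox processes with intensities $\mu\otimes\nu_k$ converge in law to $\Xi$, on sets of heights bounded away from $0$ and $\infty$. For bounded continuous $g\ge0$ on $\mathcal Y$ supported on such a set, $\E\exp(-\M\,\nu_k(1-e^{-g}))$ therefore has a positive limit. The Laplace transform of $\M$ is strictly decreasing, so $\nu_k(1-e^{-g})$ converges. The void probabilities $\E e^{-\M\nu_k(\cdot)}$ show in the same way that the $\nu_k$ are tight on such sets. Hence $\nu_k$ converges to a measure $\nu$, and $\Xi$ has the stated law. Comparing its void probabilities with (i) gives the last claim.
\end{proof}

\subsection{Phases and scaling}

Subcritical chaos is characterized by its behaviour under Cameron--Martin shifts \cite{Shamov}. In the same spirit we use a shift of small norm that is concentrated at a single peak. For a point $y$, let $e^\lambda y$ denote $y$ with its profile multiplied by $e^\lambda$.

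\begin{lemma}\label{lem:scale}
For every $\lambda\in\C$ and every measurable $H\ge0$,
\[
 \E\sum_jH(e^\lambda y_j,\Pi-\delta_{y_j})=e^{\alpha\Re\lambda}\;\E\sum_jH(y_j,\Pi-\delta_{y_j}).
\]
\end{lemma}
\begin{proof}
Proposition \ref{prop:cm} and the stability property show that, for $h=\log(1-\bar\zeta z)$,
\begin{equation}\label{eq:equiv}
 \text{the law of }(\G+h,e^h\Pi)\text{ has density }R_h\text{ with respect to that of }(\G,\Pi).
\end{equation}
Property \eqref{eq:equiv} is preserved when we add two functions $h$. It is also preserved under uniform limits on a disc of radius larger than one. Approximating $e^h$ by its Taylor polynomials, we obtain \eqref{eq:equiv} for every polynomial $h$ with $h(0)=0$.

Let $k$ be large, let $\ell=\sum_{p\le k}1/p$, and let $\vartheta^\circ$ be a multiple of $2\pi/k$ nearest to $\vartheta$. Put
\[
 h_\vartheta(z)=\frac\lambda\ell\sum_{p=1}^k\frac{(ze^{-\ii\vartheta^\circ})^p}p .
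\]
Then $|h_\vartheta|\le|\lambda|$ on $\T$ and $\langle h_\vartheta,h_\vartheta\rangle=|\lambda|^2/\ell$. As $k\to\infty$, we have $h_\vartheta(e^{\ii\vartheta})\to\lambda$, and $h_\vartheta\to0$ elsewhere on $\T$. Write $h^j=h_{\vartheta_j}$. Apply \eqref{eq:equiv} for each value of $\vartheta^\circ$ to the sum over the points with that value, and add the results:
\begin{equation}\label{eq:campbell}
 \E\sum_jH\bigl(e^{h^j}y_j,\,e^{h^j}(\Pi-\delta_{y_j})\bigr)=\E\sum_jH(y_j,\Pi-\delta_{y_j})\,R_{h^j}.
\end{equation}

Let $\varphi\ge0$ be continuous with compact support in $(0,\infty)$. Let $g\ge0$ be bounded and continuous, zero near $0$, and at least $1$ above $e^{-4|\lambda|}\inf\operatorname{supp}\varphi$. Define $H_0$ by
\[
 H_0(y_j,\Pi-\delta_{y_j})=\varphi(\|f_j\|_\infty)\exp\Bigl(-\sum_{l\ne j}g(\|f_l\|_\infty)\Bigr).
\]
Suppose that $H$ is $H_0$ times a bounded continuous function. If the sum on the left of \eqref{eq:campbell} has $r$ nonzero terms, then it is at most $Cre^{1-r}$. So it is bounded uniformly in $k$, and the same holds with $2\lambda$ in place of $\lambda$. The $\vartheta_j$ are distinct, so by dominated convergence the left side of \eqref{eq:campbell} tends to $\E\sum_jH(e^\lambda y_j,\Pi-\delta_{y_j})$.

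The function $H_0$ involves only the heights. By Lemma \ref{lem:cox} and Mecke's formula, the identity we are proving holds for $H_0$, both with $\lambda$ and with $2\lambda$. Also $R_{h^j}^2=R_{2h^j}\,e^{2|\lambda|^2/(\theta\ell)}$. So \eqref{eq:campbell} gives
\[
 \E\sum_jH_0(y_j,\Pi-\delta_{y_j})\,R_{h^j}^{\,p}\ \longrightarrow\ e^{p\alpha\Re\lambda}\;\E\sum_jH_0(y_j,\Pi-\delta_{y_j}),\qquad p=1,2.
\]
Expanding the square, we conclude that
\[
 \E\sum_jH_0(y_j,\Pi-\delta_{y_j})\bigl(R_{h^j}-e^{\alpha\Re\lambda}\bigr)^2\longrightarrow0 .
\]
By the Cauchy--Schwarz inequality we may therefore replace $R_{h^j}$ by $e^{\alpha\Re\lambda}$ in \eqref{eq:campbell}, for every $H$ of the above form. As $\varphi$ varies, these functions determine the two measures in the statement.
\end{proof}

\begin{proposition}\label{prop:Pi}
\leavevmode
\begin{enumerate}
\item[(a)] The law of $\Pi$ is unchanged when the $f_j$ are multiplied by independent uniform phases.
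\item[(b)] The process $\sum_j\delta_{(\vartheta_j,f_j)}$ is a Cox process with intensity $\mu\otimes\tilde\nu$. The measure $\tilde\nu$ depends only on $\theta$, and $\int g(\lambda f)\,\tilde\nu(df)=|\lambda|^\alpha\int g\,d\tilde\nu$ for all $g\ge0$ and all complex $\lambda\ne0$.
\item[(c)] If $d<\infty$, then $\omega_j'=e^{\ii d\vartheta_j}$. If $d=\infty$, then given the $(\vartheta_j,f_j)$, the $\omega_j'$ are independent and uniform on $\T$.
\end{enumerate}
\end{proposition}
\begin{proof}
The heights are distinct by Lemma \ref{lem:cox}. Take $\lambda$ imaginary in Lemma \ref{lem:scale}, and let $H$ vanish unless its first argument is the $j$-th highest point. Then rotating the $j$-th highest profile leaves the law of $\Pi$ unchanged. This gives (a).

An entire centred profile $f$ is determined by $[f^2]$ up to a unimodular constant. So (a) and Lemma \ref{lem:cox} give the Cox property in (b), with $\tilde\nu$ the rotation invariant lift of $\nu$. The scaling follows from Lemma \ref{lem:scale} and Mecke's formula, on taking $H(y,\Pi')=g(f)\,\mathbf 1\{\Pi'\text{ has no height above }1\}$.

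In (c), let $d=\infty$. Take disjoint closed arcs $I_1,I_2$, and apply Proposition \ref{prop:rot} with $t_1=t/(N-2n)$ and $t_2=0$. By the Lipschitz bound in Lemma \ref{lem:cluster}, the approximation there is also uniform. The rotation multiplies the marks $\omega'$ over $I_1$ by $e^{-\ii t}$. In the limit it changes neither the locations nor the profiles. A fixed angle is almost surely not among the $\vartheta_j$, so we may use the stability property and then let $I_2$ increase to the complement of $I_1$. Thus the law of $\sum_j\delta_{(\vartheta_j,f_j,\omega_j')}$ is invariant under rotating the marks over any one arc. Now use finer and finer partitions of $\T$, recalling that the $\vartheta_j$ are distinct.
\end{proof}

\subsection{The stable limit}

\begin{proof}[Proof of Theorem \ref{th:main} for $\theta>1$]
By \eqref{eq:cL}, $c_n^{(N)}/w_m=mL(U)$. Also $w_m/w_n\to2^{1-\sqrt\theta}$.

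\emph{One peak.} Let $f\in L^2(\R)$ have compact support, and define $f^m(e^{\ii x/m})=f(x)$ for $|x|\le\pi m$. Then
\[
 mX_l(f^m)=\frac1{2\pi}\int e^{-\ii lx/m}\bigl(T(e^{\ii x/m})-1\bigr)f(x)\,dx .
\]
Realize the Gaussian variables in the proof of Lemma \ref{lem:dec} as $g_k=\sqrt m\,(\mathcal B_{k/m}-\mathcal B_{(k-1)/m})$, for a standard complex Brownian motion $\mathcal B$. At $z=e^{\ii x/m}$, the variable $Y_r$ converges in $L^2$, locally uniformly in $x$, to the iterated It\^o integral
\[
 \int_{2/\kappa>t_1>\dots>t_r>1}\frac{\theta^{r/2}e^{\ii x(t_1-t_2+\cdots)}}{\sqrt{t_1\cdots t_r}}\,d\mathcal B_{t_1}\,d\overline{\mathcal B}_{t_2}\cdots .
\]
The series over $r$ converges uniformly by \eqref{eq:W}. This is a form of the diffusion limit of \cite{KS}. Hence $(mX_n(f^m),mX_{N-n}(f^m))$ converges in law to a pair $(X(f),X'(f))$ whose law depends only on $\theta$, $\kappa$ and $f$.

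Put $Z(f)=X(f)+\overline{X'(f)}$. It is centred and real-linear in $f$. By \eqref{eq:L24} we have $\E|Z(f)|^2\le C\|f\|^2_{L^2(\R)}$, and the definitions extend to all of $L^2(\R)$. If $\kappa=\frac12$, then $X=X'$, so $Z(f)$ is real.

By \eqref{eq:sym}, a peak $(\vartheta,f,\omega,\omega')$ contributes to $mL(U)$ a variable that is asymptotically distributed, given $\eta$, as
\begin{equation}\label{eq:onepeak}
 \bar\omega X(f)+\eta\,\omega\omega'\,\overline{X'(f)}\ \eqd\ u\,Z(\bar u\bar\omega f),\qquad\text{where } u^2=\eta\omega' .
\end{equation}

\emph{All peaks.} Fix $p\in(\alpha,2)$ and $\eps>0$. Let $U^\sharp$ be the restriction of $U$ to the arcs of radius $R/m$ around the points of $\Pi_m$ of height above $\eps$. By Lemma \ref{lem:cluster}, for large $R$ we have $|U-U^\sharp|\le\eps$ with high probability. In that case \eqref{eq:L24} gives
\[
 \E_m|mL(U-U^\sharp)|^2\le C\eps^{2-p}\,m\|U\|_p^p .
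\]
By Lemma \ref{lem:size} the right side is small in probability when $\eps$ is small, uniformly in $m$.

By Skorokhod's representation we may suppose that $\Pi_m\to\Pi$ almost surely, with $T$ and $\eta$ independent of these processes, and we condition on the processes. The finitely many pieces of $U^\sharp$ eventually lie in fixed disjoint arcs, and each has $L^1$ norm $O(1/m)$. By \eqref{eq:decX}, their contributions are asymptotically independent given $\eta$. Let $m\to\infty$, then $R\to\infty$, and then $\eps\to0$. By Proposition \ref{prop:Pi}(a), the factors $\bar u\bar\omega$ in \eqref{eq:onepeak} can be dropped, and we obtain
\begin{equation}\label{eq:series}
 \frac{c_n^{(N)}}{w_m}\ \overset d\longrightarrow\ \sum_ju_jZ_j(f_j),\qquad u_j^2=\eta\omega_j' .
\end{equation}
Here the $Z_j$ are independent copies of $Z$. The series converges in $L^2$ given $\Pi$ and $\eta$, because $\sum_j\|f_j\|^2_{L^2(\R)}<\infty$.

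\emph{The law of the series.} Define
\[
 \psi(\xi)=\int\E\bigl(1-\cos\Re(\bar\xi Z(f))\bigr)\,\tilde\nu(df)\in[0,\infty].
\]
By Proposition \ref{prop:Pi}(b), $\psi(t\xi)=|t|^\alpha\psi(\xi)$ for real $t\neq0$, and $\tilde\nu$ is symmetric. Apply the exponential formula for Poisson processes, together with Proposition \ref{prop:Pi}(c). The characteristic function of the series in \eqref{eq:series} is
\begin{align*}
 &\E\exp\Bigl(-\int\psi\bigl(\xi e^{-\ii(\phi+\frac d2\vartheta)}\bigr)\,\mu(d\vartheta)\Bigr)&&\text{if }d<\infty,\\
 &\E\exp\Bigl(-\M\int_\T\psi(\xi z)\,dz\Bigr)&&\text{if }d=\infty.
\end{align*}
The average $\int_\T\psi(\xi z)\,dz$ is a multiple of $|\xi|^\alpha$. If $\kappa=\frac12$, and in particular if $d<\infty$, then $Z$ is real and $\psi(\xi)$ is a multiple of $|\Re\xi|^\alpha$. This proves \eqref{eq:main} with a constant $C(\theta,\kappa)\in[0,\infty]$ that depends neither on $d$ nor on the subsequence. So the whole sequence converges.

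The constant is finite, because the series in \eqref{eq:series} is a finite random variable, whose characteristic function is continuous at $0$. By Theorem \ref{th:PZ}(i) and Bernstein's inequality, $m\|U\|_2^2$ is bounded below in probability. The second part of Lemma \ref{lem:unif} then gives $\liminf_n\P(|c_n^{(N)}|\ge cw_n)\ge c$, with $c$ depending only on $\theta$. Hence $C(\theta,\kappa)$ is bounded away from zero, uniformly in $\kappa>0$.

\emph{The case $\kappa=0$.} By Lemmas \ref{lem:unif} and \ref{lem:size}, the variables $(c_n^{(N)}-c_n^{(Kn)})/w_n$ are tight, and they tend to zero in probability as $n\to\infty$ and then $K\to\infty$. So $c_n^{(N)}/w_n$ is tight. Each of its subsequential limits is the limit as $K\to\infty$ of the laws \eqref{eq:main} with $d=\infty$ and $\kappa=1/K$. It follows that $C(\theta,1/K)$ has a finite limit $C(\theta,0)$, which is positive by the uniform lower bound. This proves \eqref{eq:main} for $\kappa=0$, including $N=\infty$.
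\end{proof}

\begin{thebibliography}{LNPZ26}

\bibitem[AN25]{AN} C.~Atherfold and J.~Najnudel. The Fourier coefficients of the critical holomorphic multiplicative chaos. arXiv:2508.13849, 2025.

\bibitem[AS14]{AS} E.~A\"id\'ekon and Z.~Shi. The Seneta--Heyde scaling for the branching random walk. \emph{Ann. Probab.} 42, 2014.

\bibitem[CN19]{CN} R.~Chhaibi and J.~Najnudel. On the circle, Gaussian multiplicative chaos and beta ensembles match exactly. arXiv:1904.00578, 2019.

\bibitem[DG04]{DG} P.~Diaconis and A.~Gamburd. Random matrices, magic squares and matching polynomials. \emph{Electron. J. Combin.} 11(2), Research Paper 2, 2004.

\bibitem[Har20]{Harper} A.~J.~Harper. Moments of random multiplicative functions, I. \emph{Forum Math. Pi} 8, e1, 2020.

\bibitem[HKS$^+$96]{Haake} F.~Haake, M.~Ku\'s, H.-J.~Sommers, H.~Schomerus and K.~\.Zyczkowski. Secular determinants of random unitary matrices. \emph{J. Phys. A} 29, 1996.

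\bibitem[JS17]{JS} J.~Junnila and E.~Saksman. Uniqueness of critical Gaussian chaos. \emph{Electron. J. Probab.} 22, no.~11, 2017.

\bibitem[Kah85]{Kahane} J.-P.~Kahane. Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec} 9, 1985.

\bibitem[KK17]{KK} R.~Killip and R.~Kozhan. Matrix models and eigenvalue statistics for truncations of classical ensembles of random unitary matrices. \emph{Comm. Math. Phys.} 349, 2017.

\bibitem[KN04]{KN} R.~Killip and I.~Nenciu. Matrix models for circular ensembles. \emph{Int. Math. Res. Not.}, no.~50, 2004.

\bibitem[KS09]{KS} R.~Killip and M.~Stoiciu. Eigenvalue statistics for CMV matrices: from Poisson to clock via random matrix ensembles. \emph{Duke Math. J.} 146, 2009.

\bibitem[LN24]{LN} G.~Lambert and J.~Najnudel. Subcritical multiplicative chaos and the characteristic polynomial of the C$\beta$E. arXiv:2407.19817, 2024.

\bibitem[LNPZ26]{LNPZ} G.~Lambert, J.~Najnudel, E.~Paquette and O.~Zeitouni. The mass of the critical C$\beta$E chaos. arXiv:2611.38764, 2026.

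\bibitem[Mad17]{Madaule} T.~Madaule. Convergence in law for the branching random walk seen from its tip. \emph{J. Theoret. Probab.} 30, 2017.

\bibitem[MNT87]{MNT} A.~M\'at\'e, P.~Nevai and V.~Totik. Extensions of Szeg\H o's theory of orthogonal polynomials, II. \emph{Constr. Approx.} 3, 1987.

\bibitem[NPS20]{NPS} J.~Najnudel, E.~Paquette and N.~Simm. Secular coefficients and the holomorphic multiplicative chaos. arXiv:2011.01823, 2020; \emph{Ann. Probab.} 51, 2023.

\bibitem[NPSV25]{NPSV} J.~Najnudel, E.~Paquette, N.~Simm and T.~Vu. The Fourier coefficients of the holomorphic multiplicative chaos in the limit of large frequency. arXiv:2502.14863, 2025.

\bibitem[O'D14]{OD} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem[PZ25]{PZ} E.~Paquette and O.~Zeitouni. The extremal landscape for the C$\beta$E ensemble. \emph{Forum Math. Sigma} 13, 2025; arXiv:2209.06743.

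\bibitem[Rem20]{Remy} G.~Remy. The Fyodorov--Bouchaud formula and Liouville conformal field theory. \emph{Duke Math. J.} 169, 2020.

\bibitem[Sha16]{Shamov} A.~Shamov. On Gaussian multiplicative chaos. \emph{J. Funct. Anal.} 270, 2016.

\bibitem[Sim05]{Simon} B.~Simon. \emph{Orthogonal Polynomials on the Unit Circle, Part 1}. American Mathematical Society, 2005.

\end{thebibliography}
\end{document}
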